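\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\E{\mathbb{E}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\cX{\mathcal{X}}
\def\ocH{\overline{\cH}}
\def\ocM{\overline{\cM}}
\def\ct{\mathrm{ct}}
\def\bh{\mathbf{h}}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title[Lowest weight cohomology of $\cM_g$]{Double covers, canonical forms, and lowest weight cohomology of $\cM_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the loci in $\cM_g$ of double covers of curves of genus $h$, and show that their rational cohomology classes are nonzero for $h$ from $3$ to within a constant of $g/3$. It follows that $H^i(\cM_g;\Q)$ is nonzero for every even $i$ from $2g+2$ to within a constant of $8g/3$. This carries the nonvanishing that Chan, Galatius, and Payne proved in degree $4g-6$ to a number of nontautological degrees that is linear in $g$. The main step is to show that $\ocM_{g,n}$ has positive geometric genus whenever $g\geq3$ and $n-g$ exceeds an absolute constant. We do this by $L^2$ extension from chains of curves, using the positivity of the Ceresa cycle.
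\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Fix integers $h\geq1$ and $g\geq2h$. The subject of this paper is the locus $\cH_{g,h}\subset\cM_g$ of smooth curves of genus $g$ that are double covers of a curve of genus $h$. It is closed, of codimension $g+h-2$, and it can be described as
\begin{enumerate}
\item the image of a Hurwitz space of covers with $2g+2-4h$ branch points; or
\item the image of the fixed set, in Teichm\"uller space, of a mapping class of order two.
\end{enumerate}
We use these loci to find cohomology of $\cM_g$ in a long range of unstable degrees.

\begin{theorem}\label{thm:nonvanishing}
There is a constant $c_0$ such that $H^i(\cM_g;\Q)$ is nonzero for every $g$ and every even $i$ with
\[
2g+2\ \leq\ i\ \leq\ \tfrac83\,g-c_0 .
\]
More precisely, the class of $\cH_{g,h}$ in this group is nonzero, where $h=i/2-g+2$.
\end{theorem}

Here is the background. Tautological classes show that $H^i(\cM_g;\Q)$ is nonzero for all even $i\leq2g-4$, and they vanish in higher degrees \cite{Faber,Looijenga}. Chan, Galatius, and Payne proved that $H^{4g-6}(\cM_g;\Q)$ is nonzero for $g=3$, $g=5$, and $g\geq7$, with dimension growing at least exponentially \cite[Theorem~1.1]{CGP}. Their classes have top weight. The recent proof of the Deligne--Drinfeld conjecture \cite{OpenAI,Willwacher} shows that there are no further top weight classes in that degree.

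Work in other weights has given exponential growth of $H^{4g-6-k}(\cM_g;\Q)$ for a finite list of $k$, including all $0\leq k\leq73$ other than $1,4,7,71$ \cite{PW2,PW11,CLPW}. At the other end of the nontautological range, van Zelm showed that $[\cH_{12,1}]\neq0$ \cite{vanZelm}. Arena, Canning, Clader, Haburcak, Li, Mok, and Tamborini then showed that one of $[\cH_{g,1}]$ and $[\cH_{g,2}]$, in degrees $2g-2$ and $2g$, is nonzero for each $g\geq16$ \cite{Arena}. Euler characteristics guarantee far more cohomology, but do not locate it in any given degree \cite{HarerZagier,Borinsky}.

These results identify boundedly many nonzero groups above degree $2g-4$, each within a bounded distance of $2g$ or $4g$. Theorem~\ref{thm:nonvanishing} identifies $g/3-O(1)$ of them. All lie below the middle degree $3g-3$, where top weight cohomology vanishes. Our classes are algebraic, so they have the lowest possible weight.

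\medskip

The proof has two parts. The first relates double covers to \emph{canonical forms}, that is, holomorphic differential forms of top degree.

\begin{theorem}\label{thm:criterion}
Let $h\geq3$ and $n\geq1$, and put $g=2h+n-1$. If $\ocM_{h,n}$ has a nonzero canonical form, then $[\cH_{g,h}]\neq0$ in $H^{2g+2h-4}(\cM_g;\Q)$.
\end{theorem}

\noindent This mechanism is not new. Graber and Pandharipande studied double cover loci by pulling them back to a diagonal in the boundary \cite{GP}, and holomorphic forms are used in \cite{vanZelm,Arena} to pass to the interior. We include a short proof of the statement that we need. The difficulty is to verify its hypothesis when $n$ is comparable to $h$, and this is the second part.

\begin{theorem}\label{thm:forms}
There is a constant $c_1\geq0$ such that $\ocM_{g,n}$ has a nonzero canonical form whenever $g\geq3$ and $n\geq g+c_1$.
\end{theorem}

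Results on the Kodaira dimension of $\ocM_{g,n}$, such as \cite{HarrisMumford,Logan}, produce sections of large powers of the canonical bundle, which do not suffice here. We construct sections of the canonical bundle itself by analytic means.

Antisymmetrizing in $g$ of the marked points gives one copy of the Hodge line bundle on $\cM_g$. This line bundle has a second semipositive metric, which Hain and Reed derived from the Ceresa cycle \cite{HainReed}. Using both metrics, we extend forms from the boundary stratum of long chains of curves of bounded genus. On each interior link $(C,p,q)$ of such a chain, the Hain--Reed metric is very positive in the directions that move the point $[q-p]$ of the Jacobian, and this yields forms on the stratum to start from. The remaining marked points take care of the two ends of the chain.

\medskip

Theorem~\ref{thm:nonvanishing} falls short of the statement one would most like, which is nonvanishing in every degree from $2g$ up to the middle. We obtain nothing in odd degrees or between $8g/3$ and $3g-3$. Also, unlike \cite{CGP}, we produce only one class in each degree. Remark~\ref{rem:limits} explains where the ratio $8/3$ comes from.

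\section{Chains of curves, Jacobians, and curvature}\label{sec:chains}

This section introduces the three semipositive forms used in the paper and compares two of them. All stacks are smooth Deligne--Mumford stacks over $\C$ with quasiprojective coarse spaces, unless they are described as closed subsets.

We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and write $c_1(L)$ for the curvature form of a Hermitian line bundle $L$. If $F$ is a Hermitian bundle and $\varphi$ is a function, then $Fe^{-\varphi}$ is the same bundle with squared norms multiplied by $e^{-\varphi}$. Thus $c_1(Le^{-\varphi})=c_1(L)+dd^c\varphi$.

\subsection{The Hodge bundle and normal functions}

Let $\cM_g^\ct$ be the moduli stack of curves of compact type. The Hodge bundle $\E$ on $\cM_g^\ct$ has a smooth $L^2$ metric, which is Nakano semipositive \cite{Griffiths}. So are its tensor powers and their pullbacks. We write $\lambda=c_1(\det\E)$. This form is pulled back from a K\"ahler form on Siegel space. By the local Torelli theorem, it is positive definite at nonhyperelliptic smooth curves.

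Let $V$ be a variation of Hodge structure of weight $-1$ with polarization $Q$. A normal function $\nu$ is in particular a section of the flat torus bundle $V_\R/V_\Z$. So $d\nu$ is a $1$-form with values in $V_\R$, and $Q(d\nu,d\nu)$ is a real $2$-form. Let $\langle\nu\rangle$ be this form multiplied by a universal constant, normalized as follows. On the universal principally polarized abelian variety $\cX_g$, the tautological section gives a form $\theta$, and we require $\theta$ to represent the principal polarization on each fiber.

The form $\langle\nu\rangle$ is semipositive of type $(1,1)$ \cite[Theorem~13.1]{Hain}. It is quadratic in $\nu$, so it is also defined and semipositive for rational multiples of normal functions.

\subsection{The Ceresa cycle}

Let $C$ be a curve of compact type and genus $g\geq2$. Put $H=H_1(C;\Q)$, and let $\zeta\in\wedge^2H$ be the class of $C$ in its Jacobian. We polarize $(\wedge^3H)(-1)$ by the determinant of the intersection form, and write $\wedge^3_0H$ for the orthogonal complement of $H\wedge\zeta$.

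A point $x\in C$ determines an Abel--Jacobi image $C_x$ in the Jacobian. The Ceresa cycle $C_x-[-1]_*C_x$ defines a normal function $\tilde\nu(C,x)$ for $(\wedge^3H)(-1)$. With the appropriate sign convention, translating a $1$-cycle $Z$ by $u$ adds $2u\wedge[Z]$ to the Abel--Jacobi invariant of $Z-[-1]_*Z$. Hence the projection $\nu$ of $\tilde\nu$ to $\wedge_0^3H$ does not depend on $x$, and $\langle\nu\rangle$ is a smooth form on $\cM_g^\ct$. See \cite{Hain} for these constructions.

\begin{theorem}[\cite{HainReed,deJong,Wilms}]\label{thm:HR}
For $g\geq3$ there is a smooth function $\Phi_g\colon\cM_g\to(-\infty,0]$ with the following properties.
\begin{enumerate}
\item The form $\mu_g=\lambda+dd^c\Phi_g$ is a positive constant multiple of $\langle\nu\rangle$. In particular, it extends to a smooth semipositive form on $\cM_g^\ct$.
\item Suppose the $j$th node of a curve of compact type has smoothing parameter $t_j$ and cuts it into pieces of genus $a_j$ and $g-a_j$. Then, on the deformation space of this curve,
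\[
\Phi_g=\sum_j\frac{a_j(g-a_j)}{2g+1}\log|t_j|^2+(\text{a smooth function}).
\]
\end{enumerate}
\end{theorem}

Let us match this with the sources. Hain and Reed construct a smooth Hermitian line bundle on $\cM_g^\ct$, the biextension bundle, whose curvature is a positive multiple of $\langle\nu\rangle$. They identify it with
\[
(\det\E)^{8g+4}\Big(-\sum_{a\leq g/2}4a(g-a)\Delta_a\Big),
\]
the restriction of Moriwaki's divisor class. On $\cM_g$, its norm is $e^{\beta_g}$ times the $L^2$ norm for a smooth function $\beta_g$. So $\Phi_g=-\beta_g/(4g+2)$ satisfies (1) and (2).

By \cite{deJong}, up to an additive constant, $\beta_g$ is a positive linear combination of the Kawazumi--Zhang invariant and the Faltings $\delta$-invariant. The first is nonnegative \cite{Zhang} and the second is bounded below \cite{Wilms}. We may therefore subtract a constant to make $\Phi_g\leq0$.

\subsection{Chains}

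Let $\bh=(h_1,\dots,h_r)$ be a sequence of integers, each at least $2$, with sum $g$. Put $S_\bh=\cM_g$ if $r=1$, and otherwise
\[
S_\bh=\cM_{h_1,1}\times\cM_{h_2,2}\times\dots\times\cM_{h_{r-1},2}\times\cM_{h_r,1}.
\]
We write its points as $(C_1,q_1),(C_2,p_2,q_2),\dots,(C_r,p_r)$, and call the $C_i$ \emph{links}. Let $S_\bh^\ct$ be the corresponding product of moduli of curves of compact type.

Gluing $q_i$ to $p_{i+1}$ gives a map $S_\bh^\ct\to\cM_g^\ct$, along which we pull back $\E$, $\lambda$, and $\mu_g$. The pullback of $\E$ is the orthogonal sum of the Hodge bundles $\E_i$ of the links, so $\lambda=\sum\lambda_i$. For $1<i<r$, let
\[
z_i=[q_i-p_i]\in\operatorname{Jac}(C_i),\qquad \theta_i=\langle z_i\rangle .
\]

\begin{proposition}\label{prop:chain}
Suppose $r\geq3$. Then, on $S_\bh$,
\[
\mu_g\ \geq\ \frac{2}{2g+1}\sum_{1<i<r}\Big(\sum_{j<i}h_j\Big)\Big(\sum_{k>i}h_k\Big)\,\theta_i .
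\]
\end{proposition}

\begin{proof}
We first compute $\langle\nu\rangle$ on any chain with $r\geq2$. Write $H=\bigoplus H_i$ and $\zeta=\sum\zeta_i$. Put $p_1=q_1$ and use this as the base point. The Abel--Jacobi image of the chain is the sum of the cycles $(C_j)_{p_j}$, with the $j$th translated by $\sum_{1<i<j}z_i$. Hence
\[
\tilde\nu=\sum_i\tilde\nu(C_i,p_i)+2\sum_{1<i<j}z_i\wedge\zeta_j
=\sum_i\nu_i+\sum_{i,j}w_{ij}\wedge\zeta_j .
\]
Here $\nu_i$ belongs to $\wedge_0^3H_i$ and $w_{ij}$ belongs to $H_i$. For $i\neq j$, we have $w_{ij}=2z_i$ if $1<i<j$, and $w_{ij}=0$ otherwise.

The subspaces $\wedge_0^3H_i$ and $H_i\wedge\zeta_j$ are mutually orthogonal. The polarization on $H_i\wedge\zeta_j$ is $n_{ij}=h_j-\delta_{ij}$ times that of $H_i$, and $\sum_jn_{ij}=g-1$. Projecting away from $H\wedge\zeta$ subtracts from each $w_{ij}$ the weighted mean $\frac1{g-1}\sum_kn_{ik}w_{ik}$. The usual formula for a variance now gives
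\begin{equation}\label{eq:variance}
\langle\nu\rangle=\sum_i\langle\nu_i\rangle+\frac1{g-1}\sum_i\sum_{j<k}n_{ij}n_{ik}\langle w_{ij}-w_{ik}\rangle .
\end{equation}

Next we find the constant in Theorem~\ref{thm:HR}(1). Take $\bh=(2,g-2)$, fix $C_1$ and $(C_2,p_2)$, and let $q_1$ move along $C_1$. Up to a constant, $w_{11}$ is $-2$ times the Abel--Jacobi map of $C_1$. Since $\int_{C_1}\theta=2$, formula~\eqref{eq:variance} gives
\[
\int_{C_1}\langle\nu\rangle=\frac{8(g-2)}{g-1}.
\]
On this family $\det\E$ is trivial and $\Delta_2$ has degree $-2$, so
\[
\int_{C_1}\mu_g=\frac{4(g-2)}{2g+1}.
\]
Therefore $\mu_g=\frac{g-1}{2(2g+1)}\langle\nu\rangle$.

Every term in~\eqref{eq:variance} is semipositive. Keep only the terms with $j<i<k$, for which $\langle w_{ij}-w_{ik}\rangle=4\theta_i$. This gives the inequality.
\end{proof}

\section{Square integrable forms}\label{sec:L2}

For a smooth Hermitian vector bundle $F$ on a stack $X$, let $A^2(X,F)$ be the space of holomorphic sections $f$ of $K_X\otimes F$ with $\int_X|f|^2<\infty$. No volume form is needed to define this integral. Square integrable holomorphic functions extend across proper analytic subsets, so $A^2(X,F)$ is unchanged when $X$ is replaced by a dense Zariski open subset.

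\subsection{The extension theorem}

Let $X$ be irreducible, and let $Y\subset X$ be a smooth irreducible closed substack of codimension $c$. A function $\Psi\colon X\to[-\infty,0]$ \emph{has a pole along $Y$} if the following holds on some Zariski open set meeting $Y$. The function $\Psi$ is smooth away from $Y$, and near each point of $Y$,
\[
\Psi=c\log\sum|y_j|^2+\psi,
\]
where $\psi$ is smooth and the $y_j$ are holomorphic generators of the ideal of $Y$. Two cases will occur, and in each we define a Hermitian bundle $F_Y$ on $Y$.
\begin{enumerate}
\item[(a)] $Y$ is a divisor, and $\Psi=\log|t|^2+\psi$ near each of its points. Then $F_Y$ is $F|_Y$ tensored with the conormal bundle, with the metric $|dt|^2=e^{-\psi}$.
\item[(b)] $Y$ is a fiber of a submersion, and $\Psi$ is pulled back from a function with a pole at the corresponding point of the base. Then $F_Y=F|_Y$.
\end{enumerate}

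We use the Ohsawa--Takegoshi theorem in the following form.

\begin{theorem}[{\cite[Theorem~4]{Ohsawa}, \cite[Theorem~2.8]{Demailly}}]\label{thm:OT}
In either case, suppose the general point of $Y$ has no automorphisms, and $Fe^{-s\Psi}$ is Nakano semipositive for $0\leq s\leq2$ wherever $\Psi$ is smooth. If $A^2(Y,F_Y)\neq0$, then $A^2(X,F)\neq0$.
\end{theorem}

The cited theorems apply to Stein manifolds. They extend any section of $(K_X\otimes F)|_Y$ that is square integrable for the residue measure of $\Psi$ to an element of $A^2(X,F)$. In cases (a) and (b), adjunction identifies these sections with $A^2(Y,F_Y)$. To reduce to the Stein case, replace $X$ by an affine open subscheme that meets $Y$ and on which $\Psi$ is smooth away from $Y$.

\subsection{Poles of small curvature}

To apply Theorem~\ref{thm:OT} we need poles whose negative curvature is controlled. This is easy if a large multiple of $\lambda$ is available.

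\begin{lemma}\label{lem:end}
For $h\geq3$, there are an integer $M_h>0$ and a function $\Psi$ on $\cM_h$, with a pole at a curve without automorphisms, such that $M_h\lambda+2dd^c\Psi\geq0$.
\end{lemma}

\begin{proof}
Choose coordinates $y_j$ centered at such a curve, on a small closed ball on which $\lambda$ is positive definite and $\sum|y_j|^2<1$. Multiply $(3h-3)\log\sum|y_j|^2$ by a cutoff function supported in the ball, and take $M_h$ large.
\end{proof}

The next lemma uses only a small multiple of $\lambda$, at the price of a large multiple of $\theta$. The idea of cutting off a potential on a large embedded region is borrowed from bounds for Seshadri constants in terms of injectivity radii, as in \cite{HwangTo}.

\begin{lemma}\label{lem:link}
Let $h\geq3$ and $\epsilon>0$, and pull $\theta$ back to $\cM_{h,2}$ by $(C,p,q)\mapsto[q-p]$. There are a number $m>0$ and a function $\Psi$ on $\cM_{h,2}$, with a pole at a point without automorphisms, such that
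\[
dd^c\Psi\geq-\epsilon\lambda-m\theta .
\]
\end{lemma}

\begin{proof}
We first choose the point. Fix a curve $C$ without automorphisms. The group $\Sp_{2h}(\Z)$ acts on the real torus $\operatorname{Jac}(C)=H_1(C;\R)/H_1(C;\Z)$. The points $[q-p]$ generate this torus. So, for $\gamma\neq1$, the equation $\gamma[q-p]=[q-p]$ defines a proper real analytic subset of $C\times C$. By Baire's theorem, we can choose $p\neq q$ so that $[q-p]$ has trivial stabilizer. Let $b_0\in H_1(C;\R)$ be a lift of $[q-p]$.

Let $f\colon\cM_{h,2}\to\cX_h$ be the map in the statement, and put $x=(C,p,q)$. Since $C$ is not hyperelliptic, the Torelli map is an immersion at $C$, and the difference map $C\times C\to\operatorname{Jac}(C)$ is an injective immersion off the diagonal. Hence $f$ is an immersion at $x$. Also, by the Torelli theorem, $f^{-1}(f(x))$ is finite.

Next we construct a function on the universal cover of $\cX_h$. Realize Siegel space as the domain $\D$ of symmetric complex matrices $w$ with $1-w\bar w>0$, with $\operatorname{Jac}(C)$ at $w=0$. Identify $H_1(C;\R)$ with $\C^h$ by a unitary frame, and let $b$ be the coordinate on it. The universal cover is $\D\times H_1(C;\R)$, with holomorphic coordinates $w$ and $z=b+w\bar b$, and
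\[
\lambda=-dd^c\log\det(1-w\bar w).
\]
The form $\theta$ is constant in the coordinate $b$. Its null space is exactly the tangent space to the complex submanifolds $b=\text{const}$. With $d=\dim\cM_{h,2}$, put
\[
u=d\log\Big(\sum|w_{jk}|^2+|z|^2\Big)+\frac\epsilon2\log\det(1-w\bar w)-|b|^2 .
\]
This function is smooth away from the origin. Since $\sum|w_{jk}|^2\leq h$ and $|z|\leq2|b|$, it tends to $-\infty$ as $(w,b)$ leaves every compact set.

Take a small closed ball $B$ around the origin, and a constant $a$ such that $u+a>1$ on $\partial B$. Let $\chi$ be a smooth convex function with $\chi(s)=0$ for $s\leq-1$ and $\chi(s)=s$ for $s\geq1$. Define $v=u+a$ on $B$ and $v=\chi(u+a)$ outside $B$. Then $v$ is compactly supported and smooth away from the origin.

The form $dd^c|b|^2$ vanishes on the submanifolds $b=\text{const}$. So $\frac\epsilon2\lambda-dd^c|b|^2$ is positive definite on the null space of $\theta$. By compactness, there is $m_0>0$ such that $dd^c|b|^2\leq\frac\epsilon2\lambda+m_0\theta$ on the support of $v$. The first term of $u$ is plurisubharmonic, and $\chi$ is convex with $0\leq\chi'\leq1$. Hence
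\[
dd^cv\geq-\epsilon\lambda-m_0\theta .
\]

Finally we descend to $\cX_h$. For $N>0$, the map $(w,b)\mapsto(w,N(b-b_0))$ is holomorphic, preserves $\lambda$, and multiplies $\theta$ by $N^2$. So $v_N(w,b)=v(w,N(b-b_0))$ satisfies
\[
dd^cv_N\geq-\epsilon\lambda-N^2m_0\theta.
\]
Its support lies in the product of a fixed compact set $K\subset\D$ with a ball of radius $O(1/N)$ around $b_0$. Only finitely many $\gamma\in\Sp_{2h}(\Z)$ satisfy $\gamma K\cap K\neq\emptyset$, and none of them but the identity fixes $b_0$ modulo the lattice.

For large $N$, the translates of $v_N$ under $\Sp_{2h}(\Z)\ltimes\Z^{2h}$ therefore have disjoint supports, and these form a locally finite family. Their sum is a function on $\cX_h$ that is bounded above and satisfies the same inequality. Pull it back by $f$ and subtract a constant. Because $f$ is an immersion at $x$, the result has a pole there.
\end{proof}

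\section{Canonical forms on $\ocM_{g,n}$}\label{sec:forms}

We now prove Theorem~\ref{thm:forms}. We cut $\cM_g$ down to a chain stratum one divisor at a time, spending a little positivity at each step, in the manner of Angehrn and Siu \cite{AngehrnSiu}. Bisecting the links keeps the total cost bounded independently of $g$.

\subsection{Splitting a link}

\begin{definition}
A \emph{tame line bundle} on $S_\bh$ is a line bundle on $S_\bh^\ct$, with a smooth metric over $S_\bh$, such that each local frame $\sigma$ satisfies
\[
-\log|\sigma|^2=\sum_jb_j\log|t_j|^2+(\text{a smooth function}).
\]
Here the $t_j$ are local equations for the branches of the boundary, and the $b_j$ are real numbers.
\end{definition}

The coefficient $b_j$ depends only on the boundary divisor containing the branch. The curvature of a tame line bundle extends smoothly to $S_\bh^\ct$.

\begin{lemma}\label{lem:split}
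Let $\bh'$ be obtained from $\bh$ by replacing an entry $h_i$ with two entries $a,a'\geq3$ whose sum is $h_i$. If $r=1$, assume $a\neq a'$. Put $c=aa'/(2h_i+1)$. Let $L$ be a tame line bundle on $S_\bh$ with
\[
c_1(L)\geq\alpha+\frac3c\,\lambda_i,
\]
where $\alpha$ is a smooth semipositive form on $S_\bh^\ct$. Then there is a tame line bundle $L'$ on $S_{\bh'}$ with $c_1(L')\geq\alpha$ such that, for every $k\geq0$,
\[
A^2(S_{\bh'},L'\otimes\E^{\otimes k})\neq0\quad\Longrightarrow\quad A^2(S_\bh,L\otimes\E^{\otimes k})\neq0 .
\]
\end{lemma}

\begin{proof}
Gluing identifies $Y=S_{\bh'}$ with the open stratum of a boundary divisor $D\subset S_\bh^\ct$. Its general point has no automorphisms. Let $X=S_\bh\cup Y$, which is open in $S_\bh^\ct$.

Let $\Phi$ be the pullback of $\Phi_{h_i}$ from the $i$th link. Forgetting marked points pulls smoothing parameters back to monomials in smoothing parameters. So $Le^{-s\Phi}$ is tame for every $s$, by Theorem~\ref{thm:HR}(2), and its coefficient along $D$ exceeds that of $L$ by $sc$. By Theorem~\ref{thm:HR}(1), we have $dd^c\Phi\geq-\lambda_i$, and hence
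\begin{equation}\label{eq:reserve}
c_1(Le^{-s\Phi})\geq\alpha\qquad\text{for }0\leq s\leq3/c .
\end{equation}

Twisting $L$ by a multiple of $D$ changes nothing over $S_\bh$. We may therefore assume that its coefficient $b$ along $D$ lies in $(-1,0]$. Put
\[
s_0=-b/c,\qquad F=Le^{-s_0\Phi}\otimes\E^{\otimes k},\qquad\Psi=\Phi/c .
\]
The metric on $F$ is smooth on $X$, and $\Psi$ has a pole along $Y$ as in case (a). Since $s_0+2/c\leq3/c$, the curvature hypothesis of Theorem~\ref{thm:OT} follows from~\eqref{eq:reserve}.

The tame line bundle $L(-D)e^{-(s_0+1/c)\Phi}$ has coefficient zero along $D$. It therefore restricts to a tame line bundle $L'$ on $S_{\bh'}$. We have $c_1(L')\geq\alpha$, by~\eqref{eq:reserve} and continuity, and $F_Y=L'\otimes\E^{\otimes k}$.

If $A^2(Y,F_Y)\neq0$, then Theorem~\ref{thm:OT} gives a nonzero element of $A^2(X,F)$. Since $e^{-s_0\Phi}\geq1$, this element lies in $A^2(S_\bh,L\otimes\E^{\otimes k})$.
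\end{proof}

\subsection{Reduction to a chain}

Apply Lemma~\ref{lem:link} with $\epsilon=1/8$ to each $h$ with $500\leq h<1000$, and let $m$ be the largest of the resulting constants. Fix an integer
\[
e\geq\max(1000,\,20m).
\]
This choice does not depend on $g$.

\begin{proposition}\label{prop:reduction}
Let $g\geq4e$. There are a sequence $\bh=(e,h_2,\dots,h_{r-1},e)$ with sum $g$ and $500\leq h_i<1000$ for $1<i<r$, and a tame line bundle $L$ on $S_\bh$, such that
\begin{equation}\label{eq:final}
c_1(L)\geq\frac14\sum_i\lambda_i+2m\sum_{1<i<r}\theta_i
\end{equation}
and, for every $k\geq0$,
\[
A^2(S_\bh,L\otimes\E^{\otimes k})\neq0\quad\Longrightarrow\quad A^2(\cM_g,\det\E\otimes\E^{\otimes k})\neq0 .
\]
\end{proposition}

\begin{proof}
Start on $\cM_g$ with the tame line bundle $(\det\E)e^{-\Phi_g/2}$. Its norm is at least the $L^2$ norm, and its curvature is $\frac12\mu_g+\frac12\lambda$. We apply Lemma~\ref{lem:split} repeatedly, maintaining an inequality
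\[
c_1(L)\geq\tfrac12\mu_g+\sum\epsilon_i\lambda_i .
\]
When the $i$th link is split, both new links receive the coefficient $\epsilon_i-3/c$, and the other coefficients are unchanged. We call $3/c$ the cost of the split.

First split $(g)$ into $(e,g-e)$, and then into $(e,g-2e,e)$. Since $g\geq4e$, both splits have $c\geq e/4$. Together they cost at most $24/e\leq0.024$.

Then, as long as some interior link has genus $h\geq1000$, split it into links of genus $\lfloor h/2\rfloor$ and $\lceil h/2\rceil$. Here $c\geq(h^2-1)/(8h+4)\geq h/9$, so the cost is at most $27/h$. Each new link has genus at most $2h/3$. The bisections leading to any one link therefore cost at most
\[
\frac{27}{1000}\sum_{j\geq0}\Big(\frac23\Big)^j=0.081
\]
in total. So every $\epsilon_i$ stays above $1/4$, and every application of the lemma is valid. At the end, all interior links have $500\leq h_i<1000$.

For an interior link, the sums $\sum_{j<i}h_j$ and $\sum_{j>i}h_j$ are both at least $e$. They add up to at least $g/2$, so their product is at least $eg/4$. Proposition~\ref{prop:chain} gives
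\[
\tfrac12\mu_g\ \geq\ \frac{eg}{4(2g+1)}\sum\theta_i\ \geq\ \frac e{10}\sum\theta_i\ \geq\ 2m\sum\theta_i ,
\]
which proves~\eqref{eq:final}.
\end{proof}

\subsection{Forms on the chain}

\begin{proposition}\label{prop:sections}
With $\bh$ and $L$ as in Proposition~\ref{prop:reduction}, the space $A^2(S_\bh,L\otimes\E^{\otimes k})$ is nonzero for all $k\geq2eM_e$.
\end{proposition}

\begin{proof}
Put
\[
P=L\otimes(\det\E_1)^{M_e}\otimes(\det\E_r)^{M_e},\qquad F=P\otimes\E^{\otimes(k-2eM_e)} .
\]
Antisymmetrization embeds $F$ in $L\otimes\E^{\otimes k}$ and scales norms by a constant. So it suffices to show that $A^2(S_\bh,F)\neq0$.

Write $S_\bh=S_1\times\dots\times S_r$. For $1<i<r$, let $\Psi_i$ be the function on $S_i$ from Lemma~\ref{lem:link}, and let $Y_i$ be the point where it has its pole. For $i=1$ and $i=r$, let $\Psi_i$ be the pullback to $S_i=\cM_{e,1}$ of the function from Lemma~\ref{lem:end}. It has a pole along a fiber $Y_i$ of the universal curve. By~\eqref{eq:final} and the two lemmas,
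\[
c_1(P)+s\,dd^c\Psi_i\geq0\qquad\text{for all }i\text{ and }0\leq s\leq2 .
\]
Let $X_i=S_1\times\dots\times S_i\times Y_{i+1}\times\dots\times Y_r$. Theorem~\ref{thm:OT} applies to each inclusion $X_{i-1}\subset X_i$, in case (b). Since $X_r=S_\bh$, it remains to show that $A^2(X_0,F)\neq0$.

Now $X_0$ is a product of two smooth projective curves of genus $e$. On this surface $\E$ is trivial and $P$ is nef. Riemann--Roch gives
\[
\chi(K_{X_0}\otimes P)=(e-1)^2+\tfrac12P\cdot(P+K_{X_0})\geq(e-1)^2 .
\]
Also $h^2(K_{X_0}\otimes P)=h^0(P^{-1})\leq1$, because $P$ is nef. Hence $K_{X_0}\otimes P$ has a nonzero section, and so does $K_{X_0}\otimes F$. It is square integrable because $X_0$ is compact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forms}]
The fiber of $\E^{\otimes n}$ at a curve $C$ is $H^0(C^n,K_{C^n})$, with its $L^2$ norm up to a constant. By Fubini's theorem, a nonzero element of $A^2(\cM_g,\E^{\otimes n})$ is a nonzero square integrable canonical form on $\cM_{g,n}$. Such a form extends holomorphically to $\ocM_{g,n}$. So it suffices to show that $A^2(\cM_g,\E^{\otimes n})\neq0$.

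Suppose $g\geq4e$ and $n\geq g+2eM_e$. Then this follows from Propositions~\ref{prop:reduction} and~\ref{prop:sections}, together with the embedding $\det\E\subset\E^{\otimes g}$.

Suppose $3\leq g<4e$ and $n\geq gM_g$. Apply Theorem~\ref{thm:OT} to the bundle
\[
(\det\E)^{M_g}\otimes\E^{\otimes(n-gM_g)}\subset\E^{\otimes n},
\]
using the pole from Lemma~\ref{lem:end}. Here $Y$ is a point, so $A^2(Y,F_Y)\neq0$, and the claim follows again.

We may take $c_1$ to be the largest of $2eM_e$ and the finitely many numbers $gM_g$ with $3\leq g<4e$.
\end{proof}

\section{Double cover loci}\label{sec:covers}

Here we prove Theorem~\ref{thm:criterion}, following the strategy of \cite{GP,vanZelm,Arena}. Fix $h\geq3$ and $n\geq1$, and put
\[
g=2h+n-1,\qquad p=\dim\cM_{h,n}=3h-3+n .
\]
A double cover of a curve of genus $h$ by a curve of genus $g$ has $2n$ branch points. So $\cH_{g,h}$ has pure dimension $3h-3+2n$, and its codimension is $p$. Let $\ocH_{g,h}$ be its closure in $\ocM_g$.

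Choose a nonempty Zariski open set $U\subset\cM_{h,n}$ such that the underlying unpointed curves have no automorphisms, and the $n$ bundles of tangent lines at the marked points are trivial over $U$. Then $U$ is a smooth variety. Let
\[
\xi\colon U\times U\longrightarrow\ocM_g
\]
be the map that glues two pointed curves along their corresponding marked points. Write $\Delta_U$ for the diagonal of $U\times U$.

\subsection{Pulling back to the boundary}

\begin{lemma}\label{lem:pushoff}
If $a\in H^*(\ocM_g;\Q)$ restricts to zero on $\cM_g$, then $\xi^*a=0$.
\end{lemma}

\begin{proof}
Let $\widehat\cM_g\to\ocM_g$ be the real oriented blowup along the boundary. It is an orbifold with corners whose interior is $\cM_g$, so the pullback of $a$ to $\widehat\cM_g$ is zero. Its fiber over a nodal curve is a product of circles, one for each node. The circle at a node consists of the directions in the tensor product of the two tangent lines there. These line bundles are trivial over $U\times U$, so $\xi$ lifts to $\widehat\cM_g$.
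\end{proof}

\begin{lemma}\label{lem:diagonal}
The class $\xi^*[\ocH_{g,h}]\in H^{2p}(U\times U;\Q)$ is a positive multiple of $[\Delta_U]$.
\end{lemma}

\begin{proof}
We show that $\xi^{-1}(\ocH_{g,h})=\Delta_U$ as sets. This has the expected codimension $p$, and $\ocM_g$ is smooth, so the intersection multiplicity is then positive.

Automorphisms extend to stable limits, and the invariant part of the Hodge bundle has constant rank in a family. Hence each curve $C$ in $\ocH_{g,h}$ has an involution $\iota$ with $\dim H^0(C,\omega_C)^\iota=h$.

Suppose $C$ is glued from $(A,x_1,\dots,x_n)$ and $(A',x'_1,\dots,x'_n)$ in $U$. Since $h<g$, the involution is not the identity. Neither $A$ nor $A'$ has automorphisms, so $\iota$ exchanges them. It permutes the nodes by some $\tau\in S_n$ with $\tau^2=1$.

The differentials without poles contribute $h$ to the dimension of the invariants. The quotient of $H^0(C,\omega_C)$ by these differentials is the space of residues $\rho\in\C^n$ at the $x_i$, subject to $\sum\rho_i=0$. On this quotient $\iota$ acts by $-\tau$, so it contributes the number of $2$-cycles of $\tau$. Therefore $\tau=1$, and the two pointed curves are isomorphic.

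Conversely, suppose $C$ is glued from two copies of the same pointed curve, and let $\iota$ exchange them. The local deformation $xy=t$ of a node is preserved by exchanging $x$ and $y$, so $\iota$ acts trivially on the smoothing direction of each node. The fixed locus of $\iota$ in the deformation space of $C$ is thus a submanifold that lies in no branch of the boundary. Its general point is a smooth curve with an involution whose quotient has genus $h$.
\end{proof}

\subsection{The class of the diagonal}

\begin{lemma}\label{lem:nonzero}
If $\ocM_{h,n}$ has a nonzero canonical form $\eta$, then $[\Delta_U]\neq0$.
\end{lemma}

\begin{proof}
The complement $Z=\ocM_{h,n}\smallsetminus U$ has dimension less than $p$. So the Hodge filtration on its cohomology satisfies $F^pH^p(Z;\C)=0$ \cite[Th\'eor\`eme~8.2.4]{Deligne}. Hence $[\eta]$ restricts to zero on $Z$, and it lifts to a class $a\in H^p_c(U;\C)$. Up to sign, the pairing of $[\Delta_U]$ with $a\times\bar a\in H_c^{2p}(U\times U;\C)$ is
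\[
\int_Ua\smile\bar a=\int_{\ocM_{h,n}}\eta\wedge\bar\eta\neq0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
By Lemmas~\ref{lem:diagonal} and~\ref{lem:nonzero}, the class $\xi^*[\ocH_{g,h}]$ is nonzero. By Lemma~\ref{lem:pushoff}, so is the restriction of $[\ocH_{g,h}]$ to $\cM_g$.
\end{proof}

\section{Applications}\label{sec:applications}

It remains to combine Theorems~\ref{thm:criterion} and~\ref{thm:forms}.

{\renewcommand{\thetheorem}{\ref{thm:nonvanishing}}
\begin{theorem}
There is a constant $c_0$ such that $H^i(\cM_g;\Q)$ is nonzero for every $g$ and every even $i$ with $2g+2\leq i\leq\frac83g-c_0$. More precisely, the class of $\cH_{g,h}$ in this group is nonzero, where $h=i/2-g+2$.
\end{theorem}
\addtocounter{theorem}{-1}}

\begin{proof}
Take $c_0=\frac23(c_1+5)$, and put $n=g+1-2h$. The lower bound on $i$ gives $h\geq3$. The upper bound gives
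\[
n-h=4g-5-\tfrac32i\geq c_1 .
\]
So $\ocM_{h,n}$ has a nonzero canonical form, by Theorem~\ref{thm:forms}. Theorem~\ref{thm:criterion} then shows that $[\cH_{g,h}]$ is nonzero in degree $2g+2h-4=i$.
\end{proof}

The same classes extend the results of \cite{vanZelm,Arena} on nontautological cycles.

\begin{corollary}
For every $j$ with $g+1\leq j\leq\frac43g-\frac12c_0$, there is an algebraic cycle of codimension $j$ on $\cM_g$ whose class is not tautological, either in the rational Chow ring or in cohomology.
\end{corollary}

\begin{proof}
The tautological ring of $\cM_g$ vanishes in codimension greater than $g-2$ \cite{Looijenga}. The cycle $\cH_{g,\,j-g+2}$ has codimension $j$, and its class is nonzero by Theorem~\ref{thm:nonvanishing}.
\end{proof}

\begin{remark}\label{rem:limits}
In Theorem~\ref{thm:criterion}, the degree is $3g-3-n$. Our construction of canonical forms on $\ocM_{h,n}$ needs one copy of $\det\E$ inside $\E^{\otimes n}$. This forces $n\geq h$, and hence $n>g/3$, which accounts for the ratio $8/3$. If $\ocM_{h,n}$ had a nonzero canonical form for all $n\geq1$ and all large $h$, the same argument would reach every even degree from $2g+2$ to $3g-4$ for large $g$. We have not been able to prove this.
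\end{remark}

\end{document}
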